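\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\RS}{\widehat{\mathbb{C}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Julia sets of dimension at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

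\begin{abstract}
We prove that the Julia set of a rational map is totally disconnected, is a circle or an arc of a circle, or has hyperbolic dimension, and hence Hausdorff dimension, strictly greater than $1$. This is the counterpart of a theorem of Bishop and Jones on Kleinian groups. For Hausdorff dimension, it was known for polynomials and for connected Julia sets. We also show that the hyperbolic, Hausdorff, packing, and box dimensions of the Julia set agree as soon as one of them is at most $1$, and we determine which Julia sets have zero analytic capacity. Nothing is assumed about the critical orbits. The lower bound on Hausdorff dimension extends to finitely generated rational semigroups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A \emph{rational semigroup} $G$ is a set of non-constant rational maps of the Riemann sphere $\RS$ that is closed under composition. Its \emph{Julia set} $J(G)$ consists of the points near which $G$ is not a normal family. Two cases are classical. If $G$ consists of the iterates of a rational map $f$ of degree at least $2$, then $J(G)$ is the usual Julia set $J(f)$. If $G$ is a non-elementary Kleinian group, then $J(G)$ is its limit set. Below, a \emph{circle} is a round circle in $\RS$, a \emph{continuum} is a compact connected set with more than one point, and $\HD$ stands for Hausdorff dimension.

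In 1920, Fatou \cite{Fatou} showed that if $J(f)$ is a smooth curve, then it is a circle or an arc of a circle. Bowen \cite{Bowen} discovered that rigidity of this kind is detected by dimension: the limit set of a quasi-Fuchsian closed surface group is a circle or has dimension greater than $1$. For groups, the final form of this statement is due to Bishop and Jones \cite{BJ}. They proved that the limit set of every finitely generated Kleinian group is totally disconnected, is a circle, or has dimension greater than $1$.

For rational maps, the corresponding statement has been established one class at a time. Sullivan \cite{Sullivan} treated expanding maps whose Julia set is a Jordan curve, Urba\'nski \cite{Urbanski} allowed parabolic points, and Hamilton \cite{Hamilton} treated all Julia sets that are Jordan curves. Zdunik \cite{Zdunik} settled polynomials with connected Julia set, and Przytycki \cite{Prz06} the boundaries of simply connected attracting basins. Przytycki and Zdunik \cite{PZ} then proved the full trichotomy for polynomials. Very recently, Gao and Xu \cite{GX} obtained the dichotomy for connected Julia sets of rational maps. To our knowledge, the case of a general rational map has remained open. We settle it here.

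Our results are expressed in terms of the following two notions. We write $|Df|$ for the norm of the derivative in the spherical metric.

\begin{definition}
A compact set $X\subseteq\RS$ is \emph{hyperbolic} for $f$ if $f(X)\subseteq X$ and $|Df^n|>1$ on $X$ for some $n\geq1$. The \emph{hyperbolic dimension} $\delta(f)$ is the supremum of $\HD(X)$ over all hyperbolic sets $X$.
\end{definition}

Hyperbolic sets lie in $J(f)$, so $\delta(f)\leq\HD(J(f))$.

\begin{definition}
Let $t>0$. A Borel probability measure $m$ supported in $J(f)$ is \emph{$t$-conformal} if
\begin{equation}\label{eq:conf}
m(f(S))=\int_S|Df|^t\,\mathrm{d}m
\end{equation}
whenever $f$ is injective on the Borel set $S$.
\end{definition}

The first main result is the trichotomy.

\begin{thmx}\label{thm:A}
Let $f$ be a rational map of degree at least $2$. Suppose that $J(f)$ is not totally disconnected, and is neither a circle nor an arc of a circle. Then
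\[
\HD(J(f))\geq\delta(f)>1.
\]
\end{thmx}

This includes the case $J(f)=\RS$, where the assertion about $\delta(f)$ is not automatic. The second main result solves the Painlev\'e problem for Julia sets of rational maps.

\begin{thmx}\label{thm:B}
Let $f$ be a rational map of degree at least $2$ with $J(f)\neq\RS$. There is a non-constant bounded holomorphic function on $\RS\smallsetminus J(f)$ if and only if $\HD(J(f))>1$ or $J(f)$ is a circle or an arc of a circle.
\end{thmx}

Both theorems follow from Theorems~\ref{thm:C} and~\ref{thm:D} below, which describe Julia sets of small dimension.

\begin{thmx}\label{thm:C}
Let $f$ be a rational map of degree at least $2$ with $\delta\coloneqq\delta(f)\leq1$, and let $m$ be a $\delta$-conformal measure. There exists $c>0$ such that the spherical discs $B(z,r)$ satisfy
\begin{equation}\label{eq:lower}
m(B(z,r))\geq c\,r^{\delta}\qquad\text{for all }z\in J(f)\text{ and }0<r\leq1.
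\end{equation}
The Hausdorff, packing, and upper and lower box dimensions of $J(f)$ all equal $\delta$, and the $\delta$-dimensional Hausdorff and packing measures of $J(f)$ are finite.
\end{thmx}

\begin{rem}
The hypothesis $\delta\leq1$ cannot be omitted. For a parabolic rational map, the $\delta$-conformal measure of a disc of radius $r$ about a parabolic point with $p$ petals is comparable to $r^{\delta+p(\delta-1)}$, see \cite{DU92}. Thus \eqref{eq:lower} fails for such a map whenever $\delta>1$. Moreover, Avila and Lyubich \cite{AL08,AL22} found quadratic polynomials with $\delta(f)<\HD(J(f))$.
\end{rem}

\begin{thmx}\label{thm:D}
Let $G$ be a finitely generated rational semigroup with $\HD(J(G))\leq1$. Suppose that $J(G)$ contains a continuum, or meets some rectifiable curve in a set of positive length. Then $J(G)$ is contained in a circle. If in addition $g(J(G))\subseteq J(G)$ for all $g\in G$, then $J(G)$ contains an arc.
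\end{thmx}

\begin{rem}
Theorem~\ref{thm:D} needs no hyperbolicity, discreteness, or separation condition, and it contains the trichotomy of \cite{BJ}. It is false for infinitely generated groups \cite{AZ}. Likewise, Theorem~\ref{thm:A} is false for transcendental entire functions \cite{Bishop}.
\end{rem}

The proofs in \cite{Zdunik,Prz06} rest on harmonic measure on the boundary of a simply connected basin. The proof in \cite{PZ} also uses that a polynomial Julia set that contains a continuum has a periodic component that is a continuum, and it builds a polynomial-like map around that component. For a rational map, a continuum in the Julia set may wander and may avoid the boundaries of all Fatou components \cite{McM88}. Our argument does not involve Fatou components, periodic continua, or critical orbits.

The starting point is a pair of ideas from the work of Hemmingsson, Li, and Li \cite{HLL} on conformal measures of correspondences. In \cite[Lemma~6.1]{HLL}, the Poincar\'e series at exponent $1$ is read as a total length, and is bounded from below by following all points of a closed curve at once. In \cite[Section~5]{HLL}, after Denker and Urba\'nski, the conformal measure of a small disc is estimated by mapping the disc to unit size with bounded distortion. Both steps there use control of the postcritical set, which is not available for a general rational map. Our replacement for that control is Lemma~\ref{le:key}: \emph{every} small circle centered on the Julia set passes close to a disc that can be mapped to unit size. That disc may be far smaller than the circle. However, as the radius of the circle varies up to $r$, we obtain disjoint such discs whose radii add up to a fixed multiple of $r$. A lower bound at exponent $1$ is also a lower bound at all smaller exponents, and \eqref{eq:lower} follows.

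We use several other known devices. The choice of an extremal point in Lemma~\ref{le:key} is the one in Zalcman's lemma \cite{Zalcman}. Stopping at the first iterate that becomes large is familiar from the proof of uniform perfectness \cite{MR}. Bounding packing sums by means of an iterated function system goes back to \cite{Falconer89}, see also \cite{BJ}. Blowing up at a tangent point is a standard route to rigidity, see \cite{DSU}, and the last step in the proof of Theorem~\ref{thm:D} follows Bergweiler and Eremenko \cite{BE}.

Section~\ref{sec:setting} fixes notation and states the results that we quote. In Section~\ref{sec:appl}, we derive Theorems~\ref{thm:A} and~\ref{thm:B} from Theorems~\ref{thm:C} and~\ref{thm:D}. The discs described above are constructed in Section~\ref{sec:discs}. We use them to prove Theorem~\ref{thm:C} in Section~\ref{sec:measure} and Theorem~\ref{thm:D} in Section~\ref{sec:circle}.

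\section{Julia sets, conformal measures, and rectifiability}\label{sec:setting}

The spherical metric has line element $2|\mathrm{d}z|/(1+|z|^2)$. We write $B(z,r)$ for open spherical discs, $D(z,r)$ for open Euclidean discs, and $\bD\coloneqq D(0,1)$. Unless stated otherwise, discs and distances are Euclidean. For a meromorphic function $g$ on a plane domain, put
\[
g^{\#}\coloneqq\frac{2|g'|}{1+|g|^2},
\]
extended continuously to the poles. Then, for every rational map $h$,
\begin{equation}\label{eq:chain}
|Dg(z)|=\tfrac12\bigl(1+|z|^2\bigr)g^{\#}(z)\qquad\text{and}\qquad(h\circ g)^{\#}(z)=|Dh(g(z))|\,g^{\#}(z).
\end{equation}
We use the theorems of Montel, Marty, and Hurwitz freely. We also use Zalcman's lemma \cite{Zalcman}: if a family of meromorphic functions on $\bD$ is not normal, then there are members $u_k$, points $\zeta_k$ in a compact subset of $\bD$, and numbers $\epsilon_k\searrow0$ such that $u_k(\zeta_k+\epsilon_k\zeta)$ converges locally uniformly on $\bC$ to a non-constant meromorphic function.

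We always adjoin the identity to a rational semigroup, which does not change its Julia set. The following facts are standard, compare \cite{HM}.

\begin{lemma}\label{le:basic}
Let $G$ be a rational semigroup whose Julia set $J$ is infinite.
\begin{enumerate}
\item\label{it:back} $J$ is compact, and $g^{-1}(J)\subseteq J$ for all $g\in G$.
\item\label{it:montel} If an open set $V$ meets $J$, then $\bigcup_{g\in G}g(V)$ omits at most two points.
\item\label{it:perfect} $J$ has no isolated points. In particular, it is uncountable.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $J$ is closed by definition. If $G$ is equicontinuous near $z$, then so is $\{h\circ g:h\in G\}$. Since $g$ is an open map, $G$ is then equicontinuous near $g(z)$. This gives (\ref{it:back}), and (\ref{it:montel}) is Montel's theorem.

Suppose that $V$ is open and $V\cap J$ is a single point. By (\ref{it:back}), each $g(V)$ contains at most one point of $J$. Fix four points of $J$. Then $G$ is a union of four families, each of which omits three of these points on $V$. Hence $G$ is normal on $V$, a contradiction.
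\end{proof}

For a single rational map $f$ of degree at least $2$, the Julia set is infinite and completely invariant. Moreover, every open set $V$ that meets $J(f)$ satisfies
\begin{equation}\label{eq:exact}
f^n(V\cap J(f))=J(f)\qquad\text{for all large }n.
\end{equation}
Conformal measures on $J(f)$ were first constructed in \cite{Sullivan}. We need the following refinement, which is due to Denker and Urba\'nski \cite{DU91} and Przytycki \cite{Prz93}, see also \cite[Chapter~12]{PU}.

\begin{theorem}\label{thm:DU}
For every rational map $f$ of degree at least $2$, we have $\delta(f)>0$, and there exists a $\delta(f)$-conformal measure.
\end{theorem}

We also need the main result of \cite{BE}.

\begin{theorem}[Bergweiler--Eremenko]\label{thm:BE}
Let $\Psi$ be a non-constant meromorphic function on $\bC$. If the preimage under $\Psi$ of some four-point set lies in a straight line $T$, then $\Psi(T)$ is contained in a circle.
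\end{theorem}

By \emph{length} we mean $1$-dimensional Hausdorff measure $\cH^1$. A \emph{$C^1$ arc} is the image of a compact interval under an injective $C^1$ map with nowhere vanishing derivative. A set is \emph{purely unrectifiable} if it meets every rectifiable curve in a set of length zero. A compact set $X\subseteq\bC$ has \emph{zero analytic capacity} if all bounded holomorphic functions on $\RS\smallsetminus X$ are constant. We quote four facts.
\begin{enumerate}
\item[(R1)] A continuum of finite length contains a rectifiable arc \cite[Section~3.2]{Falconer85}.
\item[(R2)] Up to a set of length zero, a rectifiable curve is covered by countably many $C^1$ arcs \cite[Theorem~15.21]{Mattila}.
\item[(R3)] A compact set $X\subseteq\bC$ that contains a continuum, or satisfies $\HD(X)>1$, does not have zero analytic capacity \cite[Chapter~19]{Mattila}.
\item[(R4)] A purely unrectifiable compact set $X\subseteq\bC$ of finite length has zero analytic capacity. This is David's theorem \cite{David}.
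\end{enumerate}

\section{Applications to Julia sets of rational maps}\label{sec:appl}

In this section, $f$ is a rational map of degree at least $2$ with Julia set $J$, and we take Theorems~\ref{thm:C} and~\ref{thm:D} for granted.

\subsection{Julia sets that contain a continuum}

\begin{prop}\label{prop:small}
Suppose that $\delta(f)\leq1$ and that $J$ is neither a circle nor an arc of a circle. Then $J$ is totally disconnected, is purely unrectifiable, and has finite spherical length.
\end{prop}

\begin{proof}
By Theorems~\ref{thm:DU} and~\ref{thm:C}, $J$ has finite spherical length, so $\HD(J)\leq1$. Suppose that $J$ contains a continuum or is not purely unrectifiable. By Theorem~\ref{thm:D}, $J$ lies in a circle and contains an arc. Hence there is an open set $V$ such that $V\cap J$ is nonempty and connected. By \eqref{eq:exact}, $J$ is connected. So it is a circle or an arc of a circle, contrary to the hypothesis.
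\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $\delta(f)\leq1$, then $J$ is totally disconnected by Proposition~\ref{prop:small}. Hence $\delta(f)>1$.
\end{proof}

Theorem~\ref{thm:C} also has a consequence in parameter space.

\begin{cor}
For $d\geq2$ and $t\leq1$, the rational maps $f$ of degree $d$ with $\HD(J(f))>t$ form an open set.
\end{cor}

\begin{proof}
By Theorems~\ref{thm:DU} and~\ref{thm:C}, we have $\HD(J(f))>t$ if and only if $\delta(f)>t$. The function $f\mapsto\delta(f)$ is lower semicontinuous \cite{Shishikura}.
\end{proof}

\subsection{Bounded holomorphic functions on the Fatou set}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
After a M\"obius conjugation, we may assume that $J\subseteq\bC$. If $\HD(J)>1$, or if $J$ is a circle or an arc, then (R3) provides the required function. In the remaining case, $\delta(f)\leq\HD(J)\leq1$ and Proposition~\ref{prop:small} applies. By (R4), $J$ has zero analytic capacity.
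\end{proof}

\section{Constructing expanding discs}\label{sec:discs}

In this section, $G$ is a rational semigroup generated by $f_1,\dots,f_q$, and its Julia set $J$ is infinite. No assumption is made on the dimension of $J$.

We begin by fixing constants. Choose $L\geq1$ with $|Df_j|\leq L$ on $\RS$ for all $j$. By the theorems of Montel and Marty, there exists $K>1$ such that every meromorphic function $\varphi$ on $D(0,1/2)$ that omits $J$ satisfies $\varphi^{\#}(0)<K$. Put $A\coloneqq KL$, and let
\[
\cF\coloneqq\bigl\{\varphi\text{ meromorphic on }\bD:\varphi^{\#}(0)\geq K\text{ and }\varphi^{\#}\leq2A\text{ on }\bD\bigr\}.
\]
By Marty's theorem, $\cF$ is compact under locally uniform convergence.

\begin{lemma}\label{le:family}
There exists $a>0$ such that for each $\varphi\in\cF$, some $\zeta\in D(0,1/2)$ satisfies $\varphi(\zeta)\in J$ and $\varphi^{\#}(\zeta)\geq2a$.
\end{lemma}

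\begin{proof}
Otherwise, there are $\varphi_k\in\cF$ with $\varphi_k^{\#}<1/k$ on $\varphi_k^{-1}(J)\cap D(0,1/2)$. We may assume that $\varphi_k\to\varphi\in\cF$. The function $\varphi$ is non-constant, and by the choice of $K$, the open set $\varphi(D(0,1/2))$ meets $J$. By Lemma~\ref{le:basic}~(\ref{it:perfect}), it contains infinitely many points of $J$. Since $\varphi$ has only finitely many critical points in $D(0,1/2)$, some $\zeta\in D(0,1/2)$ satisfies $\varphi(\zeta)\in J$ and $\varphi^{\#}(\zeta)>0$. Hurwitz's theorem gives points $\zeta_k\to\zeta$ with $\varphi_k(\zeta_k)=\varphi(\zeta)\in J$ for large $k$. Then $\varphi_k^{\#}(\zeta_k)\to\varphi^{\#}(\zeta)>0$, a contradiction.
\end{proof}

We fix such a number $a$.

\begin{definition}\label{def:expanding}
A disc $D(y,\rho)$ is \emph{expanding} if there exists $g\in G$ such that
\begin{equation}\label{eq:expanding}
g(y)\in J,\qquad\rho\,g^{\#}(y)\geq a,\qquad\text{and}\qquad\rho\,g^{\#}\leq A\ \text{ on }D(y,\rho).
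\end{equation}
\end{definition}

By Lemma~\ref{le:basic}~(\ref{it:back}), the center of an expanding disc belongs to $J$.

\begin{lemma}\label{le:branch}
There exists $\eta>0$ such that whenever \eqref{eq:expanding} holds, $g$ has a holomorphic inverse branch $\psi\colon B(g(y),\eta)\to D(y,\rho/2)$.
\end{lemma}

\begin{proof}
Let $\varphi(\zeta)$ be $g(y+\rho\zeta)$ followed by a rotation of the sphere that sends $g(y)$ to $0$. Then $|\varphi'(0)|\geq a/2$. Since $\varphi^{\#}\leq A$, we have $|\varphi|<1$ on $D(0,1/(2A))$. By Cauchy's estimates, there exists $r_1\in(0,1/(2A))$, depending only on $a$ and $A$, such that $|\varphi'-\varphi'(0)|\leq a/4$ on $\overline{D(0,r_1)}$. On this disc, $|\varphi(\zeta)-\varphi(\zeta')|\geq a|\zeta-\zeta'|/4$. So $\varphi$ is injective on $D(0,r_1)$, and the image contains $D(0,ar_1/4)$. As $r_1<1/2$, the lemma follows.
\end{proof}

The next lemma is the main step of the paper. It is the only place where finite generation is essential.

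\begin{lemma}\label{le:key}
For each $z\in J\cap\bC$ and each $s\in(0,1]$, there exists an expanding disc $D(y,\rho)$ with
\begin{equation}\label{eq:whitney}
3\rho<s-|y-z|<5\rho.
\end{equation}
\end{lemma}

\begin{proof}
Put $w(x)\coloneqq s-|x-z|$, and for $g\in G$, define
\[
N(g)\coloneqq\max\bigl\{w(x)\,g^{\#}(x):|x-z|\leq s\bigr\}.
\]
We have $N(\mathrm{id})\leq2<2K$, and \eqref{eq:chain} gives $N(f_j\circ g)\leq LN(g)$ for all $j$. Furthermore, $N$ is unbounded on $G$. Indeed, otherwise the functions $g^{\#}$ would be uniformly bounded on $D(z,s/2)$, and $G$ would be normal near $z$.

Among the elements $g\in G$ with $N(g)\geq2K$, take one of minimal word length. Then $g=f_j\circ h$ for some $j$ and some $h\in G$ with $N(h)<2K$. Therefore
\[
2K\leq N(g)<2KL=2A.
\]
Let $x$ be a point at which the maximum $N(g)$ is attained. Then $w(x)>0$. Set
\[
\rho\coloneqq w(x)/4\qquad\text{and}\qquad\varphi(\zeta)\coloneqq g(x+2\rho\zeta)\quad\text{for }\zeta\in\bD.
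\]
We have $\varphi^{\#}(0)=N(g)/2\geq K$. On $D(x,2\rho)$ we have $w>2\rho$, and hence $2\rho\,g^{\#}\leq w\,g^{\#}<2A$. Thus $\varphi\in\cF$.

Take $\zeta$ as in Lemma~\ref{le:family}, and put $y\coloneqq x+2\rho\zeta$. Then $g(y)\in J$ and $\rho\,g^{\#}(y)\geq a$. Since $|y-x|<\rho$, the disc $D(y,\rho)$ lies in $D(x,2\rho)$, where $\rho\,g^{\#}\leq A$. So $D(y,\rho)$ is expanding. Finally, $|w(y)-w(x)|<\rho$ and $w(x)=4\rho$, which gives \eqref{eq:whitney}.
\end{proof}

The lemma gives no lower bound on $\rho$. We make up for this by applying it to a whole interval of radii $s$.

\begin{prop}\label{prop:discs}
For each $z\in J\cap\bC$ and each $r\in(0,1]$, the disc $D(z,r)$ contains finitely many pairwise disjoint expanding discs $D(y_i,\rho_i)$ with
\[
\sum_i\rho_i\geq r/60.
\]
\end{prop}

\begin{proof}
For $s\in[r/2,r]$, let $D(y_s,\rho_s)$ be a disc given by Lemma~\ref{le:key}. By \eqref{eq:whitney}, it lies in $D(z,r)$, and the open interval
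\[
I_s\coloneqq\bigl(|y_s-z|-5\rho_s,\ |y_s-z|+5\rho_s\bigr)
\]
contains $s$. Finitely many of these intervals cover $[r/2,r]$. By Vitali's covering lemma, we can select pairwise disjoint ones among them whose concentric triples cover $[r/2,r]$. The selected radii $\rho_i$ satisfy $30\sum_i\rho_i\geq r/2$. The function $x\mapsto|x-z|$ maps $D(y_s,\rho_s)$ into $I_s$, so the selected discs are pairwise disjoint.
\end{proof}

\section{Conformal measures of exponent at most one}\label{sec:measure}

In this section, $f$ is a rational map of degree at least $2$, $J\coloneqq J(f)$, and expanding discs refer to the semigroup of iterates of $f$. The following estimate holds for every exponent.

\begin{lemma}\label{le:mass}
Let $m$ be a $t$-conformal measure. There exists $c_1>0$ such that every expanding disc $D(y,\rho)\subseteq D(0,2)$ satisfies $m(D(y,\rho))\geq c_1\rho^t$.
\end{lemma}

\begin{proof}
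By the chain rule, \eqref{eq:conf} also holds for the iterates of $f$. The sphere can be split into countably many Borel sets on which a given iterate is injective, so iterates send $m$-null Borel sets to $m$-null sets. By \eqref{eq:exact}, $m$ is therefore positive on every open set that meets $J$. Covering $J$ by finitely many spherical discs of radius $\eta/2$ centered on $J$, we see that
\[
c_0\coloneqq\inf_{u\in J}m(B(u,\eta))>0.
\]
Let $g=f^n$ satisfy \eqref{eq:expanding}, and let $S\subseteq D(y,\rho)$ be the image of the branch $\psi$ from Lemma~\ref{le:branch}. By \eqref{eq:chain}, $|Dg|\leq5A/(2\rho)$ on $S$. Since $g$ is injective on $S$,
\[
c_0\leq m(g(S))=\int_S|Dg|^t\,\mathrm{d}m\leq\Bigl(\frac{5A}{2\rho}\Bigr)^t m(D(y,\rho)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $z\in J$ with $|z|\leq1$, and let $0<r\leq1$. The disc $D(z,r/2)$ lies in $B(z,r)\cap D(0,2)$. Apply Proposition~\ref{prop:discs} to this disc. Since $0<\delta\leq1$, the function $x\mapsto x^{\delta}$ is subadditive, and Lemma~\ref{le:mass} gives
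\[
m(B(z,r))\geq c_1\sum_i\rho_i^{\delta}\geq c_1\Bigl(\sum_i\rho_i\Bigr)^{\delta}\geq c_1\Bigl(\frac{r}{120}\Bigr)^{\delta}.
\]
For the remaining points of $J$, apply the same argument to the conjugate of $f$ by the spherical isometry $z\mapsto1/z$. This proves \eqref{eq:lower}.

Since $m$ has total mass $1$, any pairwise disjoint discs $B(z_i,r_i)$ with $z_i\in J$ and $r_i\leq1$ satisfy $\sum_ir_i^{\delta}\leq1/c$. Hence the $\delta$-dimensional packing measure of $J$ is finite. Also, a maximal subset of $J$ with mutual spherical distances at least $2r$ has at most $c^{-1}r^{-\delta}$ points. So $J$ is covered by that many spherical discs of radius $2r$. It follows that the $\delta$-dimensional Hausdorff measure of $J$ is finite, and that the upper box dimension of $J$ is at most $\delta$. Finally, $\delta\leq\HD(J)$, and the packing and lower box dimensions lie between the Hausdorff and upper box dimensions.
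\end{proof}

\section{Sufficient conditions for a Julia set to lie in a circle}\label{sec:circle}

Throughout this section, $G$ satisfies the hypotheses of Theorem~\ref{thm:D}, and $J\coloneqq J(G)$. In particular, $J$ is infinite, so Section~\ref{sec:discs} applies. Our aim is to find expanding discs in which $J$ is almost a straight segment.

A \emph{packing} is a finite family of pairwise disjoint discs centered on $J$. Its \emph{size} is the sum of the radii. We denote by $\mathcal{V}$ the set of all critical values of all elements of $G$. This set is countable.

We first need a substitute for the conformal measure.

\begin{prop}\label{prop:packing}
There exist a disc $U$ centered on $J$ and a number $M$ such that every packing contained in $U$ has size at most $M$. Moreover, $\cH^1(J\cap U)<+\infty$.
\end{prop}

\begin{proof}
Cover $J$ by finitely many spherical discs $V_j$ of radius $\eta/2$ centered on $J$. By Lemma~\ref{le:basic}~(\ref{it:montel}) and~(\ref{it:perfect}), there are a point $p\in(J\cap\bC)\smallsetminus\mathcal{V}$ and elements $h_j\in G$ with $p\in h_j(V_j)$ for all $j$. Choose $R\in(0,1]$ so that each $h_j$ has a holomorphic inverse branch $\chi_j\colon D(p,2R)\to V_j$, and put $U\coloneqq D(p,R)$.

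Let $D(y,\rho)\subseteq U$ be an expanding disc, and take $g$ and $\psi$ as in Lemma~\ref{le:branch}. The disc $B(g(y),\eta)$ contains some $V_j$, so
\[
\phi\coloneqq\psi\circ\chi_j\colon D(p,2R)\to D(y,\rho/2)
\]
is an inverse branch of $h_j\circ g\in G$. On the convex set $D(y,\rho)$, we have $(h_j\circ g)^{\#}\leq A\rho^{-1}\max_{\RS}|Dh_j|$. Spherical and Euclidean distances are comparable on $D(p,2R)$. Hence there exists $b>0$, independent of the expanding disc, such that
\begin{equation}\label{eq:colip}
|\phi(u)-\phi(v)|\geq b\rho\,|u-v|\qquad\text{for all }u,v\in D(p,2R).
\end{equation}
Since $\phi$ maps $D(p,2R)$ into $U$, this forces $b\rho\leq1/2$.

Now let $D(y_i,\rho_i)\subseteq U$, $i=1,\dots,n$, be pairwise disjoint expanding discs, with corresponding maps $\phi_i$. We claim that $\sum_i\rho_i\leq1/b$. If not, then $n\geq2$ and $\sum_i(b\rho_i)^t=1$ for some $t>1$. The maps $\phi_i$ contract the hyperbolic metric of $D(p,2R)$ uniformly. So for each sequence $\omega\in\{1,\dots,n\}^{\mathbb N}$, the limit
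\[
\pi(\omega)\coloneqq\lim_{k\to+\infty}\phi_{\omega_1}\circ\dots\circ\phi_{\omega_k}(p)
\]
exists. It belongs to $J$ by Lemma~\ref{le:basic}~(\ref{it:back}). Let $\mu$ be the image under $\pi$ of the Bernoulli measure with weights $(b\rho_i)^t$, and let $d_0>0$ be the least distance between two of the discs $D(y_i,\rho_i/2)$. If two sequences $\omega$ and $\omega'$ first differ in position $k+1$, then \eqref{eq:colip} gives
\[
|\pi(\omega)-\pi(\omega')|\geq d_0\prod_{l=1}^{k}b\rho_{\omega_l}.
\]
Thus $\pi$ is injective and $\mu$ has no atoms. Given a Borel set $S$ with $\mu(S)>0$, consider the longest initial word common to all sequences in $\pi^{-1}(S)$. The last inequality shows that $\mu(S)\leq(\operatorname{diam}S/d_0)^t$. By the mass distribution principle, $\HD(J)\geq t>1$. This contradiction proves the claim.

Applying Proposition~\ref{prop:discs} in each disc of a packing contained in $U$, we see that the packing has size at most $M\coloneqq60/b$. Consequently, for each compact set $Z\subseteq J\cap U$ and all small $r$, a maximal $2r$-separated subset of $Z$ has at most $M/r$ points. This gives $\cH^1(Z)\leq4M$, and hence $\cH^1(J\cap U)\leq4M$.
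\end{proof}

We keep the disc $U$ for the rest of the section.

\begin{lemma}\label{le:arc}
There exists a $C^1$ arc $\Gamma\subseteq U$ with $\cH^1(J\cap\Gamma)>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:basic}~(\ref{it:montel}), every point $v\notin\mathcal{V}$, with at most two exceptions, has a neighborhood on which some element of $G$ has an inverse branch $\chi$ with values in $U$. By Lemma~\ref{le:basic}~(\ref{it:back}), $\chi$ sends points of $J$ to points of $J$.

Suppose first that $J$ contains a continuum. Choose such a point $v$ on it. Every neighborhood of $v$ contains a subcontinuum, so applying $\chi$ produces a continuum in $J\cap U$. This continuum has finite length by Proposition~\ref{prop:packing}, and it contains a rectifiable arc by (R1).

Thus, under either hypothesis of Theorem~\ref{thm:D}, (R2) gives a $C^1$ arc $\Gamma'$ with $\cH^1(J\cap\Gamma')>0$. The support of the restriction of $\cH^1$ to $J\cap\Gamma'$ is uncountable, so it contains a point $v$ as above. Let $\Gamma$ be the image under $\chi$ of a short subarc of $\Gamma'$ that is a neighborhood of $v$ in $\Gamma'$.
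\end{proof}

The bound on the size of packings improves itself near any compact set.

\begin{lemma}\label{le:tail}
Let $Z\subseteq U$ be compact and let $\epsilon>0$. There exists an open set $W$ with $Z\subseteq W\subseteq U$ such that every packing whose discs have closures in $W\smallsetminus Z$ has size at most $\epsilon$.
\end{lemma}

\begin{proof}
Let $M'\leq M$ be the supremum of the sizes of the packings whose discs have closures in $U\smallsetminus Z$. Choose one such packing $\mathcal{P}$, possibly empty, of size at least $M'-\epsilon$. Let $W$ be $U$ minus the closures of the discs of $\mathcal{P}$. Any packing as in the statement can be joined to $\mathcal{P}$, and the result has size at most $M'$.
\end{proof}

Fix $\Gamma$ as in Lemma~\ref{le:arc}. For $x\in J\cap\Gamma$ and $r>0$, we measure how far $J$ and $\Gamma$ are from each other in $D(x,r)$ by
\[
\beta(x,r)\coloneqq\frac1r\sup\bigl\{\dist(y,\Gamma)+\dist(y,J):y\in(J\cup\Gamma)\cap D(x,r)\bigr\}.
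\]

\begin{lemma}\label{le:flat}
There exists a compact set $E\subseteq J\cap\Gamma$ of positive length, containing neither endpoint of $\Gamma$, such that $\beta(x,r)\to0$ as $r\to0$, uniformly in $x\in E$.
\end{lemma}

\begin{proof}
Write $d(y)\coloneqq\dist(y,\Gamma)$. For $\theta\in(0,1)$, let $\Gamma_\theta$ be the set of $x\in\Gamma$ for which there are points $y\in J\smallsetminus\{x\}$ arbitrarily close to $x$ with $d(y)\geq\theta|y-x|$. We first show that $\cH^1(\Gamma_\theta)=0$.

Given $\epsilon>0$, take $W$ from Lemma~\ref{le:tail} with $Z=\Gamma$. Consider all discs $D(y,d(y)/2)$, with $y\in(J\cap\bC)\smallsetminus\Gamma$, whose closures lie in $W$. These closures miss $\Gamma$. By Vitali's covering lemma, there is a countable disjoint subfamily $D(y_i,d(y_i)/2)$ such that each disc of the family meets a selected disc of at least half its radius. By the choice of $W$, we have $\sum_id(y_i)\leq2\epsilon$.

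Let $x\in\Gamma_\theta$. Take $y$ as in the definition of $\Gamma_\theta$, so close to $x$ that $D(y,d(y)/2)$ belongs to the family. For some $i$, we have $d(y)\leq2d(y_i)$ and
\[
|x-y_i|\leq\frac{d(y)}{\theta}+\frac{d(y)}{2}+\frac{d(y_i)}{2}<\frac{4d(y_i)}{\theta}.
\]
So $\Gamma_\theta$ is covered by discs whose diameters add up to at most $16\epsilon/\theta$. Since $\epsilon$ is arbitrary, $\cH^1(\Gamma_\theta)=0$.

It follows that for almost every $x\in\Gamma$, all points of $J\cap D(x,r)$ lie within $o(r)$ of $\Gamma$ as $r\to0$. On the other hand, almost every $x\in J\cap\Gamma$ is a density point of $J\cap\Gamma$ with respect to arc length on $\Gamma$. For such $x$, all points of $\Gamma\cap D(x,r)$ lie within $o(r)$ of $J$. Hence $\beta(x,r)\to0$ for almost every $x\in J\cap\Gamma$.

The functions $\beta(\cdot,2^{-k})$ are lower semicontinuous, and hence Borel. By Egorov's theorem, they tend to $0$ uniformly on a compact set $E\subseteq J\cap\Gamma$ of positive length that avoids the endpoints of $\Gamma$. Since $\beta(x,r)\leq2\beta(x,2^{-k})$ for $2^{-k-1}\leq r\leq2^{-k}$, this set has the required property.
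\end{proof}

\begin{lemma}\label{le:meet}
There are arbitrarily small expanding discs whose closures meet $E$.
\end{lemma}

\begin{proof}
Since $\cH^1(E)>0$, there exists $\ell>0$ such that the diameters of the sets in any cover of $E$ add up to at least $\ell$. Take $W$ from Lemma~\ref{le:tail} with $Z=E$ and $\epsilon=\ell/300$. Let $r\in(0,1]$ be so small that the closed $r$-neighborhood of $E$ lies in $W$.

Choose a maximal $2r$-separated set $\{z_1,\dots,z_n\}\subseteq E$. The discs $D(z_i,2r)$ cover $E$, so $4rn\geq\ell$. The discs $D(z_i,r)$ are pairwise disjoint. Applying Proposition~\ref{prop:discs} in each of them, we obtain a packing by expanding discs of radius at most $r$, with closures in $W$, and of size at least
\[
nr/60\geq\ell/240>\epsilon.
\]
By the choice of $W$, one of these closures meets $E$.
\end{proof}

It remains to pass to a limit in these discs.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
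By Lemma~\ref{le:meet}, there are expanding discs $D(y_k,\rho_k)$ and points $x_k\in E$ with $|y_k-x_k|\leq\rho_k\to0$. We may assume that $x_k\to x\in E$. Let $T$ be the straight line through $0$ parallel to the tangent of $\Gamma$ at $x$.

By Lemma~\ref{le:flat}, $\beta(x_k,\lambda\rho_k)\to0$ for each fixed $\lambda>0$. Since $y_k\in J$, this gives $\dist(y_k,\Gamma)=o(\rho_k)$. As $\Gamma$ is a $C^1$ arc and $x$ is not an endpoint, the sets $(\Gamma-y_k)/\rho_k$ converge to $T$. Here, convergence of sets $S_k$ to $T$ means the following:
\begin{enumerate}
\item[(i)] each finite accumulation point of a sequence $\zeta_k\in S_k$ belongs to $T$;
\item[(ii)] each point of $T$ is the limit of a sequence $\zeta_k\in S_k$.
\end{enumerate}
Using $\beta(x_k,\lambda\rho_k)\to0$ once more, we see that the sets $J_k\coloneqq((J\cap\bC)-y_k)/\rho_k$ also satisfy (i) and (ii).

Let $g_k\in G$ satisfy \eqref{eq:expanding} for $D(y_k,\rho_k)$, and put $\varphi_k(\zeta)\coloneqq g_k(y_k+\rho_k\zeta)$ for $\zeta\in\bD$. Since $\varphi_k^{\#}\leq A$, we may assume that $\varphi_k$ converges locally uniformly to a meromorphic function $\varphi$ on $\bD$. Then $\varphi(0)\in J$ and $\varphi^{\#}(0)\geq a$. If $\varphi(\zeta)\in J$, then Hurwitz's theorem gives $\zeta_k\to\zeta$ with $\varphi_k(\zeta_k)=\varphi(\zeta)$ for large $k$. By Lemma~\ref{le:basic}~(\ref{it:back}), $\zeta_k\in J_k$, so $\zeta\in T$ by (i). We have shown that
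\begin{equation}\label{eq:line}
\varphi^{-1}(J)\subseteq T.
\end{equation}

Suppose that $g(J)\subseteq J$ for all $g\in G$. Then $\varphi_k(J_k\cap\bD)\subseteq J$. Since $J$ is closed, (ii) gives $\varphi(T\cap\bD)\subseteq J$. As $\varphi$ is injective near $0$, the set $J$ contains an arc. This proves the last assertion of the theorem.

We return to the general case. Since $\varphi$ is injective near $0$ and $\varphi(0)\in J$, the family $\{g\circ\varphi:g\in G\}$ is not normal on $\bD$. Zalcman's lemma provides $h_k\in G$, $\xi_k\in\bD$, and $\epsilon_k\searrow0$ such that
\[
\Psi_k(\zeta)\coloneqq h_k\bigl(\varphi(\xi_k+\epsilon_k\zeta)\bigr)
\]
converges locally uniformly on $\bC$ to a non-constant meromorphic function $\Psi$. By Lemma~\ref{le:basic}~(\ref{it:back}) and \eqref{eq:line}, $\Psi_k^{-1}(J)$ lies in the line $T_k\coloneqq(T-\xi_k)/\epsilon_k$. By Hurwitz's theorem, each point of $\Psi^{-1}(J)$ is therefore the limit of a sequence of points $\zeta_k\in T_k$. All the lines $T_k$ are parallel to $T$, so $\Psi^{-1}(J)$ lies in a single line $T'$ parallel to $T$.

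Since $J$ has at least four points, Theorem~\ref{thm:BE} shows that $\Psi(T')$ lies in a circle $C$. By Picard's theorem, $\Psi$ omits at most two values. So all but at most two points of $J$ belong to $\Psi(T')\subseteq C$. Since $J$ has no isolated points, $J\subseteq C$.
\end{proof}

\begin{thebibliography}{McM88}

\bibitem[AL08]{AL08} A.~Avila and M.~Lyubich, \emph{Hausdorff dimension and conformal measures of Feigenbaum Julia sets}, J. Amer. Math. Soc. \textbf{21} (2008), 305--363.

\bibitem[AL22]{AL22} A.~Avila and M.~Lyubich, \emph{Lebesgue measure of Feigenbaum Julia sets}, Ann. of Math. (2) \textbf{195} (2022), 1--88.

\bibitem[AZ90]{AZ} K.~Astala and M.~Zinsmeister, \emph{Mostow rigidity and Fuchsian groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990), 301--306.

\bibitem[BE09]{BE} W.~Bergweiler and A.~Eremenko, \emph{Meromorphic functions with linearly distributed values and Julia sets of rational functions}, Proc. Amer. Math. Soc. \textbf{137} (2009), 2329--2333.

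\bibitem[Bis18]{Bishop} C.~J. Bishop, \emph{A transcendental Julia set of dimension 1}, Invent. Math. \textbf{212} (2018), 407--460.

\bibitem[BJ97]{BJ} C.~J. Bishop and P.~W. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. \textbf{179} (1997), 1--39.

\bibitem[Bow79]{Bowen} R.~Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{50} (1979), 11--25.

\bibitem[Dav98]{David} G.~David, \emph{Unrectifiable 1-sets have vanishing analytic capacity}, Rev. Mat. Iberoamericana \textbf{14} (1998), 369--479.

\bibitem[DSU17]{DSU} T.~Das, D.~Simmons, and M.~Urba\'nski, \emph{Dimension rigidity in conformal structures}, Adv. Math. \textbf{308} (2017), 1127--1186.

\bibitem[DU91]{DU91} M.~Denker and M.~Urba\'nski, \emph{On Sullivan's conformal measures for rational maps of the Riemann sphere}, Nonlinearity \textbf{4} (1991), 365--384.

\bibitem[DU92]{DU92} M.~Denker and M.~Urba\'nski, \emph{Geometric measures for parabolic rational maps}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 53--66.

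\bibitem[Fal85]{Falconer85} K.~J. Falconer, \emph{The geometry of fractal sets}, Cambridge University Press, 1985.

\bibitem[Fal89]{Falconer89} K.~J. Falconer, \emph{Dimensions and measures of quasi self-similar sets}, Proc. Amer. Math. Soc. \textbf{106} (1989), 543--554.

\bibitem[Fat20]{Fatou} P.~Fatou, \emph{Sur les \'equations fonctionnelles. Troisi\`eme m\'emoire}, Bull. Soc. Math. France \textbf{48} (1920), 208--314.

\bibitem[GX26]{GX} Y.~Gao and L.~Xu, \emph{Dimension dichotomy of connected Julia sets}, preprint (2026), arXiv:2612.05621.

\bibitem[Ham95]{Hamilton} D.~H. Hamilton, \emph{Length of Julia curves}, Pacific J. Math. \textbf{169} (1995), 75--93.

\bibitem[HLL24]{HLL} N.~Hemmingsson, X.~Li, and Z.~Li, \emph{Conformal measures of (anti)holomorphic correspondences}, preprint (2024), arXiv:2409.01361.

\bibitem[HM96]{HM} A.~Hinkkanen and G.~J. Martin, \emph{The dynamics of semigroups of rational functions I}, Proc. London Math. Soc. (3) \textbf{73} (1996), 358--384.

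\bibitem[Mat95]{Mattila} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[McM88]{McM88} C.~T. McMullen, \emph{Automorphisms of rational maps}, Holomorphic functions and moduli I, Math. Sci. Res. Inst. Publ., vol.~10, Springer, 1988, pp.~31--60.

\bibitem[MR92]{MR} R.~Ma\~n\'e and L.~F. da Rocha, \emph{Julia sets are uniformly perfect}, Proc. Amer. Math. Soc. \textbf{116} (1992), 251--257.

\bibitem[Prz93]{Prz93} F.~Przytycki, \emph{Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. \textbf{119} (1993), 309--317.

\bibitem[Prz06]{Prz06} F.~Przytycki, \emph{On the hyperbolic Hausdorff dimension of the boundary of a basin of attraction for a holomorphic map and of quasirepellers}, Bull. Pol. Acad. Sci. Math. \textbf{54} (2006), 41--52.

\bibitem[PU10]{PU} F.~Przytycki and M.~Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, London Math. Soc. Lecture Note Ser., vol.~371, Cambridge University Press, 2010.

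\bibitem[PZ21]{PZ} F.~Przytycki and A.~Zdunik, \emph{On Hausdorff dimension of polynomial not totally disconnected Julia sets}, Bull. Lond. Math. Soc. \textbf{53} (2021), 1674--1691.

\bibitem[Shi98]{Shishikura} M.~Shishikura, \emph{The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets}, Ann. of Math. (2) \textbf{147} (1998), 225--267.

\bibitem[Sul83]{Sullivan} D.~Sullivan, \emph{Conformal dynamical systems}, Geometric dynamics, Lecture Notes in Math., vol.~1007, Springer, 1983, pp.~725--752.

\bibitem[Urb91]{Urbanski} M.~Urba\'nski, \emph{On the Hausdorff dimension of a Julia set with a rationally indifferent periodic point}, Studia Math. \textbf{97} (1991), 167--188.

\bibitem[Zal75]{Zalcman} L.~Zalcman, \emph{A heuristic principle in complex function theory}, Amer. Math. Monthly \textbf{82} (1975), 813--817.

\bibitem[Zdu90]{Zdunik} A.~Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. \textbf{99} (1990), 627--649.

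\end{thebibliography}

\end{document}
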